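\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\title{Delooping with Finitely Many Associahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\swapnumbers \theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbf{F}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tot}{\operatorname{Tot}}

\begin{document}

\begin{abstract}
We show that at an odd prime $p$ a bounded amount of higher associativity forces a torsion free finite $H$-space to be a loop space. The bound does not depend on the rank or the dimension of the space. For each $d$ there is an $N$ such that every $A_N$-space whose mod $p$ cohomology is a finite exterior algebra on odd generators of degree less than $2d$ is, after $p$-completion, homotopy equivalent to a $p$-compact group. If the generators have degrees $2d_i-1$ with every $d_i$ prime to $p$, then $N$ depends on $p$ alone. The main tool is a version of Lannes's theory for spaces whose cohomology is known only in a range, with a loss of range that is independent of the number of generators.
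\end{abstract}

\maketitle \tableofcontents

\section{Introduction}

The associahedra $\mathcal{K}(n)$ of \cite{Sta} measure how far a multiplication is from being that of a loop space. An $A_n$-space is a space $X$ with a unit and compatible maps
$$\mathcal{K}(i)\times X^i\to X, \qquad 2\le i\le n.$$
Thus $A_2$ means $H$-space and $A_3$ means homotopy associative. A connected space is a loop space when it has such maps for all $i$. The maps which respect these structures are parametrized by the multiplihedra, described by Iwase and Mimura in \cite{IM} and realized as convex polytopes by Forcey in \cite{For}.

Much of this theory was developed for the study of finite complexes. There a basic question is how many of the polytopes are really needed. An odd sphere, completed at an odd prime $p$, is always an $A_{p-1}$-space. It is an $A_p$-space only if its dimension is $2d-1$ with $d$ dividing $p-1$, and in that case it is a loop space \cite{Sta,Sul}. So for a sphere the first $p$ associahedra decide the matter. In \cite{Zab} Zabrodsky mixes primes to obtain finite complexes which are $A_{p-1}$-spaces and not $A_p$-spaces.

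In higher rank the loop spaces themselves are well understood. Adams and Wilkerson \cite{AW} and Dwyer, Miller and Wilkerson \cite{DMW} classify those whose generators have degrees $2d_i-1$ with all $d_i$ prime to $p$. They are the spaces of Clark and Ewing \cite{CE}. Notbohm treats the general torsion free case in \cite{Not}. The $p$-complete finite loop spaces, or $p$-compact groups \cite{DW1}, are classified for odd $p$ in \cite{AGMV}. All of this work starts from a classifying space, and so uses every associahedron. For $A_n$-spaces with $n$ finite the known results are mostly restrictions on cohomology, drawn from truncated polynomial algebras as in \cite{Iwa,Hem}, and lists of possible types in low rank. A review is in \cite{HW}.

The purpose of this paper is to prove that a fixed finite number of associahedra forces a loop structure in all ranks at once. For spaces of bounded dimension one expects this from compactness, in the spirit of \cite{Wil}. That reasoning fails for unbounded rank. An $A_N$-form on $X$ provides a classifying space only through a range of degrees proportional to $N$, and the dimension of $X$ may lie far beyond that range. We show that this small piece of a classifying space already splits $X$ into factors of bounded rank. The statement resembles Stillman's conjecture in commutative algebra \cite{AH,ESS}, where a bound on degrees gives conclusions independent of the number of variables.

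The result has three limitations. It does not cover the prime $2$ or spaces with $p$-torsion in homology. The proof gives no explicit value for $N$. Finally, $N$ is allowed to depend on the largest power of $p$ that divides one of the $d_i$, and we do not know whether this dependence is necessary.

In Section 2 we pass from $A_n$-spaces to polynomial algebras and recall what we need about $p$-compact groups. In Section 3 we bound the degrees of the generators. Section 4 states the main theorem and derives its consequences. In Section 5 we construct centralizers of elementary abelian subgroups in a range of degrees. Section 6 uses them to prove the main theorem.

\section{Projective spaces and polynomial algebras}

Throughout, $p$ is an odd prime and cohomology has coefficients in $\F$. Unless we say otherwise, spaces are $p$-completed, and so is the result of attaching cells. All bounds may depend on $p$. An unstable algebra is one over the mod $p$ Steenrod algebra. If $A$ is such an algebra we write $A^i$ for its part of degree $i$, $QA$ for its indecomposables, and $A_{\le m}$ for $A/A^{>m}$. For a finite $\F$-vector space $V$ we write $H^*V=H^*BV$. The polynomial functions on $V$, generated in degree $2$, form the subalgebra $\F[V]\subset H^*V$.

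\begin{definition}
An unstable algebra is \emph{$d$-bounded} if it is polynomial on finitely many generators of even degrees at most $2d$. A simply connected space $Y$ of finite type \emph{realizes $A$ through degree $m$} if there is given an isomorphism of unstable algebras $(H^*Y)_{\le m}\cong A_{\le m}$.
\end{definition}

The number of generators is not restricted.

\begin{lemma}\label{proj}
Let $X$ be a connected $A_n$-space with $H^*X$ exterior on finitely many odd generators of degrees at most $2d-1$, and let $n\ge 2p^2d$. Then the projective space $Y=P_{n-1}X$ realizes a $d$-bounded algebra through degree $n$, and there is a $(2n-2)$-connected map $\Omega Y\to X$.
\end{lemma}

\begin{proof}
There is a quasifibration over $P_{n-1}X$ with fiber $X$ whose total space is the $n$-fold join of $X$ \cite{Sta}. The join is $(2n-2)$-connected, which gives the map. The Pontryagin algebra $H_*\Omega Y$ is therefore exterior on odd generators in this range. So the bar spectral sequence for $H^*Y$ is polynomial on even classes through degree $n+1$. Hence $(H^*Y)_{\le n}=R_{\le n}$ for a polynomial algebra $R$ on generators of even degrees at most $2d$.

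The reduced powers of the generators have degree at most $2pd$, so they are defined in $R$. We extend them by the Cartan formula and set $\beta=0$. The Adem relations assert the equality of two ring homomorphisms \cite{BM}, so they can be checked on generators. There they only involve degrees at most $2p^2d$, in which they hold.
\end{proof}

We collect the known results about the case $n=\infty$ in one statement.

\begin{theorem}[\cite{DMW,DW1,DW2,Not,AGMV}]\label{known}
A simply connected space whose cohomology is $d$-bounded and zero in degree $2$ is the classifying space of a simply connected $p$-compact group $G$. Let $W$ be its Weyl group, $L$ the fundamental group of its maximal torus, and $V=L/p$.
\begin{enumerate}
\item $G$ is a product of simple $p$-compact groups. The group $W$ acts faithfully on $V$, and $H^*BG=\F[V]^W$.
\item For given $d$ there are finitely many such $G$ which are simple. For each of them $W$ is an irreducible $p$-adic reflection group of rank at most $d$ and order at most $d^d$, and $G$ has dimension at most $2d^2$. Moreover $V^W=0$ unless $G=SU(n)$ with $p\mid n$.
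\item The component of an equivalence in $\Map(BG,BG)$ is the classifying space of a finite group, the center of $G$.
\end{enumerate}
\end{theorem}

The bounds in (2) are read from the Shephard--Todd list, since the degrees of $W$ are at most $d$. For the last claim in (2), $V^W$ is the $p$-torsion of the center. The exotic groups have no center, and $E_6$ at $p=3$ does not have polynomial cohomology.

\section{Degree combinatorics}

The following bound is of a familiar kind; compare \cite{HW}. We include a proof because we need it to be independent of the rank. Let $\mathcal{P}_\nu$ be the finite Hopf subalgebra of the Steenrod algebra generated by $P^1,P^p,\dots,P^{p^\nu}$, and let $2\tau_\nu$ be its top degree.

\begin{theorem}\label{degrees}
Let $X$ be a connected $A_{p+1}$-space with $H^*X$ exterior on generators of degrees $2d_1-1,\dots,2d_r-1$. If no $d_i$ is divisible by $p^{\nu+1}$, then $d_i\le 3\tau_\nu$ for all $i$.
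\end{theorem}

\begin{proof}
We may pass to the universal cover. By \cite{Iwa,Hem} there is an unstable algebra
$$A=\F[y_1,\dots,y_r]/(y_1,\dots,y_r)^{p+1},\qquad |y_i|=2d_i.$$
Let $M=\max d_i$ and suppose $M>3\tau_\nu$. Start with a nonzero functional on $(QA)^{2M}$, and compose it with an element of $\mathcal{P}_\nu$ of the largest degree that leaves it nonzero. This gives a functional $e$ on $(QA)^{2\delta}$, with $\delta\ge M-\tau_\nu$, which kills the image of every $\theta\in\mathcal{P}_\nu$ of positive degree. Choose generators so that $e(y_1)=1$ and $e$ kills the others, and let $J=(y_2,\dots,y_r)$.

For such $\theta$ the element $\theta y_i$ has no term $y_1$. It has no term $y_1^j$ with $j\ge2$, since $M+\tau_\nu<2\delta$. So $\theta A\subset J$ by the Cartan formula. The right ideal generated by these $\theta$ in the algebra of reduced powers is the annihilator of $\F[\xi_1^{p^{\nu+1}},\xi_2^{p^\nu},\dots]$ in Milnor's dual. It contains $P^\delta$, the dual of $\xi_1^\delta$, because $p^{\nu+1}\nmid\delta$. Thus $y_1^p=P^\delta y_1\in J$, which is false.
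\end{proof}

\section{A finite criterion for delooping}

Two spaces have the same \emph{$k$-type} if their $k^{th}$ Postnikov sections are equivalent.

\begin{theorem}\label{main}
For every odd prime $p$ and all $d,k$ there is an $N$ with the following property. Let $X$ be a connected $A_N$-space with $H^*X$ exterior on finitely many odd generators of degrees at most $2d-1$. Then the $p$-completion of $X$ is homotopy equivalent to a $p$-compact group $G$. If $X$ is simply connected, then $G$ can be chosen so that $P_{N-1}X$ and $BG$ have the same $k$-type.
\end{theorem}

The proof is in Section~\ref{proofsec}. The last sentence says that, through any prescribed range of degrees, the loop structure is the one begun by the given $A_N$-form.

\begin{example}
Let $p=3$, and let $X$ have $a$ generators of degree $3$ and $b$ of degree $7$. The only simple $3$-compact groups with generators in these degrees are $S^3$ and $Sp(2)$. So there is one $N$, valid for all $a$ and $b$, such that $X$ is an $A_N$-space if and only if $b\le a$ and $X\simeq (S^3)^{a-b}\times Sp(2)^b$.
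\end{example}

The bound on degrees can be replaced by a divisibility condition.

\begin{theorem}\label{nonmod}
For every odd prime $p$ and every $\nu\ge0$ there is an $N$ such that a connected $A_N$-space with $H^*X$ exterior on generators of degrees $2d_1-1,\dots,2d_r-1$, with no $d_i$ divisible by $p^{\nu+1}$, is a loop space at $p$.

In particular there is an $N(p)$ such that a connected finite complex whose rational generators have degrees $2d_i-1$, with $p\nmid d_1\cdots d_r$, is a loop space at $p$ if and only if it is an $A_{N(p)}$-space at $p$.
\end{theorem}

\begin{proof}
Apply Theorems~\ref{degrees} and~\ref{main} with $d=3\tau_\nu$. In the second statement the cohomology is automatically exterior. Indeed, an even generator of the mod $p$ cohomology of a finite $H$-space gives rise to a rational generator with $p\mid d_i$ \cite{Bro}.
\end{proof}

The bound can also be made independent of the prime.

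\begin{theorem}
For every $d$ there is an $N$ with the following property. Let $X$ be a connected finite complex, not completed, with no odd torsion in its homology and with rational generators of degrees at most $2d-1$. If $X$ is an $A_N$-space, then it is a loop space at every odd prime.
\end{theorem}

\begin{proof}
We may assume $d\ge2$. Choose a prime $p'>d$ in each invertible class modulo $d!$. Take $N$ large enough for these primes and for the odd primes up to $d$. Now let $p>d$, with $p\equiv p'$ modulo $d!$. The numbers $d_i$ are the degrees of a $p'$-adic reflection group $W$. The order of any eigenvalue of an element of $W$ divides some $d_i$, so the character field lies in $\mathbf{Q}(\zeta_{d!})$. It therefore embeds in $\mathbf{Q}_p$ as well as in $\mathbf{Q}_{p'}$. Since $p\nmid|W|$, the space $\prod S^{2d_i-1}$ is a loop space at $p$ by \cite{CE}. It is $p$-equivalent to $X$ by \cite{Kum}.
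\end{proof}

\section{Spaces of maps in a range of degrees}

Let $R$ be $d$-bounded and let $f:R\to H^*V$ be a map of unstable algebras. Let $T$ be the component at $f$ of Lannes's $T_VR$ \cite{Lan}, with its universal map $c:R\to T\otimes H^*V$. The coefficients of the elements $c(x)$ span $T$. So $T$ is generated in even degrees at most $2d$, and it is polynomial by \cite{DW3}. Let $\overline T$ be the quotient of $T$ by the ideal generated by its classes of degree $2$. Both $T$ and $\overline T$ are $d$-bounded. We also write $c$ for its composites with quotient maps.

If $R=H^*Y$, then $T$ is the cohomology of a component of $\Map(BV,Y)$. This is of no direct use when $Y$ only realizes $R$ through some degree, since the high cells of $Y$ affect the mapping space in all degrees. We will instead build a space for $\overline T$ one cell at a time. The estimates must not depend on the number of generators of $R$ or on the dimension of $V$.

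\begin{lemma}\label{span}
The space $T^n$ is spanned by the coefficients of the $c(x)$ with $|x|\le 2dn$.
\end{lemma}

\begin{proof}
Extend $c$ linearly over $H^*V$ to $R\otimes H^*V$. If the $x_i$ generate $R$, then $c$ takes $x_i-f(x_i)$ into $T^{>0}\otimes H^*V$. The monomials in these differences span $R\otimes H^*V$ over $H^*V$. Those of length greater than $n$ contribute nothing to $T^n$. The rest are $H^*V$-combinations of elements of $R$ of degree at most $2dn$.
\end{proof}

Write $D^s(A;M)$ for Andr\'e--Quillen cohomology in the category of unstable algebras, that is, for the derived functors of derivations from $A$ to $M$. Our modules $M$ are always suspensions. Put $D^{s,t}(A)=D^s(A;\Sigma^t\F)$ for $t\ge1$, and call $t-s$ the \emph{stem}.

\begin{lemma}\label{conn}
Let $A$ be connected and let $I$ be an invariant ideal lying in degrees at least $n\ge2$. The map $D^s(A/I;M)\to D^s(A;M)$ is bijective if $M$ vanishes above degree $n+s-2$, and surjective if $M$ vanishes above degree $n+s-1$.
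\end{lemma}

\begin{proof}
Build a free simplicial resolution of $A/I$ over $A$ by killing homotopy groups in order, with a minimal set of generators in the lowest internal degree at each stage. We claim that the generators of simplicial degree $s\ge1$ have internal degree at least $n+s-1$. Suppose this holds through stage $s$. A nondegenerate monomial of simplicial degree $s$ then has internal degree at least $n+s-1$, with equality only for a single generator. By minimality no nonzero combination of those generators is a cycle. So $\pi_s$ lies in degrees at least $n+s$, which proves the claim. Thus the relative group in cohomological degree $s$ is zero when $M$ vanishes above degree $n+s-2$. Now use the long exact sequence.
\end{proof}

\begin{lemma}\label{lines}
The following hold for all $d$-bounded algebras $R$.
\begin{enumerate}
\item $D^{s,t}(R)=0$ in stems less than $2$. If $\overline R$ is the quotient by the classes of degree $2$, then $D^{s,t}(\overline R)\to D^{s,t}(R)$ is injective, and bijective in stems at least $3$.
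\item Given $d$ and $S$ there is a $q$ such that $D^s(R;M)=0$ whenever $s\le S$ and $M$ lies in degrees greater than $q$.
\item Given $d$ and $j$ there is an $S$ such that for $s\ge S$:
\begin{enumerate}
\item $D^{s,t}(R)=0$ in odd stems at most $j$;
\item $D^s(R;M)=0$ if $M$ is finite, vanishes above degree $s+j$, and has exact Bockstein;
\item in an even stem $e\le j$ the map $D^{s,t}(R)\to D^{s,t}(H^*K)$ is injective. Here $K$ is a product of copies of $K(\Zp,e)$, and $H^*K\to R$ takes the fundamental classes to the generators of degree $e$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal{U}$ be the category of unstable modules, and $\mathcal{V}$ the subcategory in which $P^ix=0$ for $|x|=2i$. If $A$ is free as a graded commutative algebra, then
$$D^{s,t}(A)=\Ext^s_{\mathcal V}(QA,\Sigma^t\F)$$
by \cite{Mil}. For a module $Q$ in even degrees we have
$$\Ext^s_{\mathcal V}(Q,\Sigma^t\F)=\Ext^s_{\mathcal U}(\Sigma^{-1}Q,\Sigma^{t-1}\F).$$
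To see this, take a free resolution of $Q$ in $\mathcal V$ and divide by the classes $\beta P^ix$ with $|x|=2i+1$. These form a copy of the odd part of the resolution, which is exact. The quotient is the suspension of a free resolution in $\mathcal U$.

Filtering $QR$ by degree, we find that $D^{s,t}(R)$ is built by long exact sequences from copies of the groups
$$\Ext^s_{\mathcal U}(\Sigma^{2a-1}\F,\Sigma^{t-1}\F),\qquad 1\le a\le d.$$
These are the unstable Adams $E_2$-terms of the $d$ spheres $S^1,S^3,\dots,S^{2d-1}$. The number of copies plays no role in a vanishing statement, and this is the source of our uniformity.

We use the following standard properties of these groups; see \cite{BK2,HM}. For fixed $s$ they vanish for all large $t$. They vanish for $t-s<2a$. For $t-s=2a$ they form one infinite tower, generated by composition with the Bockstein class. In each other stem they vanish for all large $s$, and for $a=1$ they vanish in the other stems altogether.

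Part (1) follows, since the kernel of $QR\to Q\overline R$ lies in degree $2$. Parts (2) and (3a) follow by filtering $M$ by degree. In (3b), $M$ has a filtration whose quotients consist of two classes joined by $\beta$, with trivial $R$-action. For large $s$ only towers occur in the long exact sequence of such a quotient, and they cancel. In (3c), the generators of degree less than $e$ contribute nothing in stem $e$ for large $s$. So restriction to $(QR)^{\ge e}$ is injective. The map $QH^*K\to(QR)^{\ge e}$ is bijective through degree $e+1$, and hence induces a bijection in stem $e$.
\end{proof}

Next we recall the obstruction theory of \cite{BK1,BK2,Bou}. Let $F^\bullet Y$ be the cosimplicial $\F$-resolution of a simply connected space $Y$ of finite type. For a finite complex $B$ the cosimplicial space $\Map(B,F^\bullet Y)$ has totalization $\Map(B,Y)$, and at a given map
$$\pi^s\pi_t\Map(B,F^\bullet Y)=D^s(H^*Y;\Sigma^tH^*B).$$
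In a fibrant pointed cosimplicial space, an element of $\pi^0\pi_j$ with $j\ge1$ lifts to $\pi_j\Tot_1$. If $\pi^{s+1}\pi_{s+j}=0$, then an element of $\pi_j\Tot_s$ lifts to $\pi_j\Tot_{s+1}$, after a change which preserves its image in $\pi_j\Tot_{s-1}$. The same holds with $j=0$ for realizing a map of unstable algebras $H^*Y\to H^*B$. The obstruction groups are then $D^{s+1}(H^*Y;\Sigma^sH^*B)$ for $s\ge1$.

Give $BV$ the cell structure of a product of lens spaces. Its $q$-skeleton $BV^q$ has cohomology $(H^*V)_{\le q}$.

\begin{lemma}\label{step}
Given $d$, $q'$ and an even $n\ge4$, there are $q>q'$ and $m$ with the following properties. Let $Y$ realize a $d$-bounded algebra $R$ through degree $m$, and let $f:R\to H^*V$ be a map of unstable algebras.
\begin{enumerate}
\item There is a map $BV^{q'}\to Y$ which induces $f$.
\item Let $Z$ be simply connected with $H^*Z=\overline T_{\le n-2}$, and let $g:Z\times BV^q\to Y$ induce $c$. For each nonzero functional $\lambda$ on $\overline T^n$ we can attach a cell $e^n$ to $Z$ and extend $g|Z\times BV^{q'}$ over $(Z\cup e^n)\times BV^{q'}$, so that the $e^n$-component of the induced map in cohomology is $(\lambda\otimes1)c$.
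\end{enumerate}
\end{lemma}

\begin{proof}
We use two approximations to $BV$. On the larger one the obstructions of low filtration will vanish, and on the smaller one those of high filtration.

We may assume $q'\ge2dn$. Add to $BV^{q'}$ a set of $(q'+1)$-cells whose Bocksteins form a basis for the image of the homology Bockstein in degree $q'$. The resulting complex $B'$ has exact Bockstein on reduced cohomology. Choose $S$ from Lemma~\ref{lines}(3) with $j=n+q'$. Then choose $q>q'$ from Lemma~\ref{lines}(2) for $S+3$, and put $B=BV^q$. Finally take $m=n+q+3$. By Lemma~\ref{conn}, applied to $H^*Y\to R_{\le m}\leftarrow R$, we may replace $H^*Y$ by $R$ in all the obstruction groups below.

The functor $T_V$ is exact and preserves free unstable algebras \cite{Lan}. Together with the choice of $q$ this gives
\begin{equation}\label{low}
D^s(R;\Sigma^tH^*B)\cong D^s(R;\Sigma^tH^*V)\cong D^{s,t}(T)\qquad(s\le S+2).
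\end{equation}
By the choice of $S$,
\begin{equation}\label{high}
D^s(R;\Sigma^tH^*B')=0\qquad(s\ge S,\ \ t-s\text{ odd and less than }n).
\end{equation}

For (1), the obstructions lie in stem $-1$. By \eqref{low} and Lemma~\ref{lines}(1) we can lift $f$ to $\Tot_{S+1}$ over $B$. We restrict this lift to $B'$ and continue by \eqref{high}.

For (2), let $K$ be the product of copies of $K(\Zp,n-2)$ indexed by the generators of $\overline T$ of degree $n-2$. Let $Z\to K$ classify integral lifts of those generators. The groups $D^{s,t}(H^*K)$ vanish outside stem $n-2$. Put $A^\bullet=F^\bullet Z$, and let $C^\bullet$ be the free $\F$-module on $A^\bullet$ divided by that on $Z$. Then $\pi_tC^\bullet=H_t(A^\bullet)/H_t(Z)$ is acyclic, since $H_*A^\bullet$ is a resolution of $H_*Z$. The map $g$ gives a map of cosimplicial spaces
$$\varphi:A^\bullet\longrightarrow \Map(B,F^\bullet Y)\times F^\bullet K\times C^\bullet,$$
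and by restriction a similar map $\varphi'$ for $B'$.

Both maps are injective on homotopy groups at each level. Indeed, let $0\ne a\in\pi_tA^s$ vanish in $\pi_tC^s$. Since $A^s$ is a product of mod $p$ Eilenberg--Mac Lane spaces, the Hurewicz image of $a$ is nonzero. It therefore comes from a nonzero $z\in H_tZ$. By Lemma~\ref{span}, $z$ pairs nontrivially with a coefficient of some $g^*x$ over $B'$. The class $x$ extends over every level of $F^\bullet Y$, so $a$ is nonzero in the first factor.

It follows that $\pi_{t-1}$ of the levelwise homotopy fiber is the cokernel on $\pi_t$. Let $E^{s,t}$ and $E'^{s,t}$ be the cohomology groups of these cokernels for $\varphi$ and $\varphi'$. We claim that in stem $t-s=n-1$,
\begin{equation}\label{rel}
E^{s,t}=0\ \text{ for }s\le S+1,\qquad E'^{s,t}=0\ \text{ for }s\ge S.
\end{equation}
By the long exact sequence we need the map on $\pi^s\pi_t$ to be onto in stem $n-1$, and the map on $\pi^{s+1}\pi_t$ to be injective in stem $n-2$. For $\varphi$, by \eqref{low}, the first component is the map
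$$D^{s,t}(\overline T_{\le n-2})\to D^{s,t}(\overline T)\to D^{s,t}(T).$$
It has both properties by Lemmas~\ref{conn} and~\ref{lines}(1), and the other two factors are zero in stem $n-1$. For $\varphi'$ the target is zero in stem $n-1$ by \eqref{high}. The component in $F^\bullet K$ is injective in stem $n-2$ by Lemmas~\ref{conn} and~\ref{lines}(3c). This proves \eqref{rel}.

Now consider
$$e_\lambda=(\lambda\otimes1)c\ \in\ \Hom(\widetilde H^*Y,\Sigma^nH^*B),$$
which is $\pi_n$ of level $0$ of the first factor. We show that it extends to an element of $E^{0,n}$. Write $\Gamma(H)$ for the free unstable algebra on the augmentation ideal of $H$, with counit $\epsilon$. The coboundary of $e_\lambda$ is, up to sign, the linear map $e_\lambda\epsilon-\tilde e_\lambda$ on $\Gamma(H^*Y)$, where $\tilde e_\lambda$ is the derivation extending $e_\lambda$.

The algebra $U=\overline T_{\le n}/\ker\lambda$ is a square zero extension of $H^*Z$ by $\Sigma^n\F$. Its linear section $\sigma$ extends to an algebra map $\Gamma(H^*Z)\to U$. The top component of that map is the cocycle $a\in\pi_nA^1$ of the extension. The algebra map $c:H^*Y\to U\otimes H^*B$ equals $(\sigma\otimes1)g^*+e_\lambda$. Extending both sides to $\Gamma(H^*Y)$ and taking top components gives
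$$e_\lambda\epsilon=g_*a+\tilde e_\lambda.$$
So the coboundary of $e_\lambda$ is the image of $\pm a$. The images of $a$ in the other two factors are coboundaries, since those factors have no cohomology in stem $n-1$. This gives the required element of $E^{0,n}$.

By \eqref{rel} we can lift this element to $\pi_{n-1}\Tot_{S+1}$ of the fiber of $\varphi$, restrict to $B'$, and then lift it through the whole tower. We obtain an element of $\pi_{n-1}$ of the fiber of $Z\to\Map(B',Y)\times K$. It consists of an attaching map $S^{n-1}\to Z$ and, in particular, an extension of $g$ over $(Z\cup e^n)\times B'$. Its class at level $0$ is the $e^n$-component of the induced map in cohomology, and this is $e_\lambda$.
\end{proof}

\begin{theorem}\label{cent}
Given $d$ and $k$ there is an $m$ with the following property. If $Y$ realizes a $d$-bounded algebra $R$ through degree $m$, then for every $f:R\to H^*V$ there is a space $Z$, built from even cells, with $H^*Z=\overline T_{\le k}$. There is also a map $Z\to Y$ which induces the natural map $R\to\overline T_{\le k}$.
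\end{theorem}

\begin{proof}
Start with a point and the map given by Lemma~\ref{step}(1). For $n=4,6,\dots$ up to $k$, apply Lemma~\ref{step}(2) to each $\lambda$ in a basis of the dual of $\overline T^n$. There are fewer than $k$ stages, so the skeleta of $BV$ can be chosen in advance, from the last stage to the first. We take all of them of dimension at least $2d\max(k,p)$.

It remains to identify the cohomology of the space $Z'$ obtained at stage $n$. The relations which describe the Steenrod operations on the generators of $R$ have degree at most $2pd\le q'$. So the induced map $R\to H^*Z'\otimes H^*BV^{q'}$ lifts to a map of unstable algebras $R\to H^*Z'\otimes H^*V$. Its adjoint is a map of unstable algebras $T\to H^*Z'$. The cells identify $H^*Z'$ with $\overline T_{\le n}$ as a vector space. By construction the adjoint agrees with the quotient map on the spanning set of Lemma~\ref{span}. Hence it is the quotient map, and the induction continues.
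\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofsec}

We prove a more general statement, in which $Y$ need not be a projective space.

\begin{theorem}\label{general}
Given $d$ and $k$ there is an $m$ with the following property. Let $R$ be $d$-bounded with $R^2=0$, and let $Y$ realize $R$ through degree $m$. Then there is a simply connected $p$-compact group $G$ such that $R\cong H^*BG$ and $Y$ has the $k$-type of $BG$.
\end{theorem}

The plan is to split $R$ into tensor factors of bounded rank, to realize this splitting on a cell complex, and to apply compactness to boundedly many factors at a time. In Lemmas~\ref{hyper} and~\ref{split}, $R$ is as in the theorem and $m$ is large in terms of $p$ and $d$ only.

We use compactness in the following form. Call a space \emph{$p$-finite} if it has finitely many components and finitely many nonzero homotopy groups, all of them finite $p$-groups. Let $Z_\alpha$ be a sequence of spaces which realize a fixed $d$-bounded algebra $A$ through degrees tending to infinity. Choose a nonprincipal ultrafilter $\omega$ on the indices. The functor
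$$K\longmapsto \operatorname*{colim}_{S\in\omega}\ \prod_{\alpha\in S}\Map(Z_\alpha,K)$$
on $p$-finite spaces preserves finite homotopy limits. So it is a $p$-profinite space, and its cohomology is $A$. Simply connected $p$-profinite spaces of finite type are equivalent to simply connected $p$-complete spaces of finite type \cite[\S3.4]{Lur}. Hence the functor is $\Map(Z_\infty,-)$ for a space $Z_\infty$ with $H^*Z_\infty=A$. This construction is natural in the sequence.

There are only finitely many $d$-bounded algebras on at most $r$ generators. So we have:

\begin{lemma}\label{compact}
Given $d$ and $r$ there is a $k$ such that any $d$-bounded algebra on at most $r$ generators which is realized through degree $k$ is the cohomology of a space. \qed
\end{lemma}

By a \emph{reflection} of $V$ we mean any $s\in GL(V)$ for which $s-1$ has rank one. The image of $s-1$ is its \emph{root line}. If $R=\F[V]^W$ and $f$ is restriction to a subspace $V'$, then $T=\F[V]^{W'}$, where $W'$ is the pointwise stabilizer of $V'$ \cite{DW3}. Since $T$ is polynomial, $W'$ is generated by reflections \cite{Ser}.

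\begin{lemma}\label{hyper}
We have $R=\F[V]^W$ for some $V$ and some $W\subset GL(V)$. For each hyperplane $H\subset V$, the root lines of the reflections in $W$ which fix $H$ span a space of dimension at most $2$.
\end{lemma}

\begin{proof}
We use the theorem of Liulevicius \cite{Liu}. If $a\ge1$ and a cohomology class $x$ of a space is killed by $\beta,P^1,P^p,\dots,P^{p^{a-1}}$, then $P^{p^a}x$ lies in the sum of the images of those operations.

For the first claim we follow \cite{DMW}. There is an embedding $f:R\to\F[V]$ which makes $\F[V]$ finite over $R$, and it is unique up to a linear isomorphism \cite{AW}. By \cite{DMW}, the component $T$ at $f$ has the form $\F[t_1^{p^{a_1}},\dots,t_r^{p^{a_r}}]$ for suitable coordinates $t_i$, and $R=T^W$ for a group $W\subset GL(V)$. Suppose that some $a_i$ is positive, and let $a=a_1$ be the least positive one. By Theorem~\ref{cent}, $\overline T$ is realized through degree $2pd$. The operations $\beta,P^1,\dots,P^{p^{a-1}}$ vanish on $\overline T$, while $P^{p^a}t_1^{p^a}\ne0$. This is a contradiction, so $T=\F[V]$.

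Now let $H$ be the kernel of a linear form $x$. Its pointwise stabilizer is an extension of a cyclic group of order $e\mid p-1$ by a group of transvections, of order $p^\kappa$ say. The root lines span a space of dimension at most $\kappa+1$. In suitable coordinates the invariants are
$$T=\F[x^e,y_1,\dots,y_\kappa,t_{\kappa+1},\dots,t_{r-1}],\qquad y_i=t_i^p-x^{p-1}t_i.$$
Here $P^1y_i=-x^{p-1}y_i$. So the image of $P^1$ on $\overline T$ lies in the ideal $(x^e)$. Suppose $\kappa\ge2$. Then $P^1(y_1^{p-1}y_2)=0$, but
$$P^p(y_1^{p-1}y_2)\equiv y_1^{p-1}y_2^p-y_1^{2p-2}y_2\not\equiv0\pmod{x^e}.$$
This contradicts the fact that $\overline T$ is realized through degree $4p^2$.
\end{proof}

\begin{lemma}\label{split}
There are decompositions $V=\bigoplus V_i$ and $W=\prod W_i$ in which each $(W_i,V_i)$ is the mod $p$ Weyl group of a simple group as in Theorem~\ref{known}(2). Thus $R=\bigotimes R_i$ with $R_i=\F[V_i]^{W_i}$.
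\end{lemma}

\begin{proof}
Put $\rho=d^d+1$. We first study the pointwise stabilizer $W'$ of a subspace of codimension at most $\rho$. Let $V_0$ be the span of its root lines. At most $p^\rho$ hyperplanes contain the subspace, so $\dim V_0\le2p^\rho$ by Lemma~\ref{hyper}. The degree $2$ classes of $T=\F[V]^{W'}$ are the forms which vanish on $V_0$. Hence $\overline T$ has $\dim V_0$ generators, and $\F[V_0]$ is free of rank $|W'|$ over $\overline T$.

By Theorem~\ref{cent} and Lemma~\ref{compact}, $\overline T=H^*BG'$ for a simply connected $p$-compact group $G'$. The uniqueness of the embedding identifies $V_0$ with the space $L/p$ of $G'$. So the Weyl group $W_{G'}$ has order $|W'|$, and restriction gives a homomorphism $W'\to W_{G'}$. The two groups have the same orbits on $V_0\otimes\overline{\mathbf F}_p$, namely the fibers of the map to $\operatorname{Spec}\overline T$. So the homomorphism is onto, and hence bijective. Thus $(W',V_0)$ is a product of simple factors as in Theorem~\ref{known}. Each reflection in $W'$ lies in one factor, and its root line lies in the corresponding summand.

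Form a graph on the reflections of $W$ by joining two of them when one acts nontrivially on the root line of the other. Reflections which are not joined commute. A connected set of at most $\rho$ reflections lies in some $W'$ as above, and therefore in one of its simple factors. Since that factor has order less than $\rho$, every component of the graph has fewer than $\rho$ elements.

So each component lies in a simple factor of some $W'$. We claim that it generates this factor. The $p$-adic reflections of the factor have order prime to $p$ and act trivially on $V/V_0$, so they are reflections of $V$. By irreducibility they form a connected set. Their root lines span the summand of $V_0$ belonging to the factor, since $\overline T^2=0$. Every other reflection in the factor acts nontrivially on that summand, and so is joined to one of them. This proves the claim.

Let $W_i$ be the group generated by the $i^{th}$ component, and let $V_i$ be the span of its root lines. Then $(W_i,V_i)$ has the required form, and $W_i$ fixes $V_j$ pointwise for $j\ne i$. Also $V=\sum V_i$, because $R^2=0$.

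It remains to show that the sum is direct. Suppose $\sum z_i=0$ with $z_i\in V_i$. Then $z_i$ is fixed by $W_i$. If $z_i\ne0$, the factor is $SU(n)$ with $p\mid n$. In that case $V_i$ consists of the vectors in $\F^n$ with sum zero, and $z_i$ is constant. Let $v_i$ be a vector in which every residue occurs $n/p$ times. Some permutation $w_i$ satisfies $w_iv_i=v_i+z_i$. If $z_i=0$, take $v_i=0$ and $w_i=1$. Now $w=\prod w_i$ fixes $v=\sum v_i$. So $w$ is a product of reflections which fix $v$. Each of these lies in one $W_j$, and therefore fixes every $v_i$. Hence $z_i=wv_i-v_i=0$ for all $i$.
\end{proof}

The proof shows that the factors are determined by $(W,V)$, and so by $R$. For a set $J$ of indices write $R_J=\bigotimes_{j\in J}R_j$.

\begin{definition}
A \emph{cell system} of dimension $m$ on an index set $I$ is a diagram of spaces $Z_J$, $J\subset I$, built from a point by attaching even cells in order of dimension. Each cell has a nonempty \emph{support} in $I$, and $Z_J$ consists of the cells with support contained in $J$. We require $H^*Z_J=(R_J)_{\le m}$, with the inclusions inducing the quotient maps. We write $Z_J^k$ for the $k$-skeleton.

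Fix $i\in I$, and let $\partial Z_I$ be the union of the $Z_J$ with $i\in J\subsetneq I$. Given a $p$-compact group $G_i$ and an isomorphism $H^*BG_i\cong R_i$, a map $Z_J^k\to BG_i$ is \emph{standard} if it induces the inclusion $R_i\to R_J$ through degree $k$. A map on $\partial Z_I$ is standard if it is so on each $Z_J$.
\end{definition}

\begin{lemma}\label{extend}
Given $d$, $b$ and $k$ there is an $m\ge k$ such that the following hold for every cell system of dimension $m$ with $|I|\le b$, and every $i\in I$.
\begin{enumerate}
\item There is a standard map $Z_{\{i\}}^k\to BG_i$ for some $G_i$.
\item If $|I|\ge2$ and $u:\partial Z_I\to BG_i$ is standard, then the restriction of $u$ to the $k$-skeleton extends to a standard map on $Z_I^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a lifting property. Write $BG_i$ as the limit of a tower of $3$-connected $p$-finite spaces $K_\nu$, and let $\Phi_\nu$ be the fiber of $BG_i\to K_\nu$. The odd homotopy groups of $BG_i$ are finite, so those of $\Phi_\nu$ are too. Their inverse limits are zero. Hence in each odd degree the map $\pi_*\Phi_{\nu'}\to\pi_*\Phi_\nu$ is zero for $\nu'$ large. Fix $\nu_0$ such that $H^*K_{\nu_0}\to H^*BG_i$ is onto. Working one dimension at a time, we find a $\nu$ such that any lifting problem for $BG_i\to K_\nu$, with relative cells of even dimensions at most $k$, has a solution over $K_{\nu_0}$. So it is enough to construct the desired maps into $K_\nu$.

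Suppose that the lemma fails, and take counterexamples $Z_{\alpha,J}$ with $m$ tending to infinity. Passing to a subsequence we may fix $I$, $i$ and the $R_j$, and in case (2) also $G_i$ and the isomorphism. Form the limit diagram $Z_{\infty,J}$. In case (1) take $BG_i=Z_{\infty,\{i\}}$. By the definition of the limit, the map $BG_i\to K_\nu$ gives maps $Z_{\alpha,\{i\}}\to K_\nu$ with the right effect on cohomology for some $\alpha$. The lifting property gives a contradiction.

In case (2), for $J\ni i$ let $M_J$ be the space of standard maps $Z_{\infty,J}\to BG_i$. By Theorem~\ref{known}(1) and the uniqueness of the factors, $Z_{\infty,J}\simeq BG'\times BG''$, where the projection $\pi$ to $BG'$ induces $R_i\subset R_J$. By Theorem~\ref{known}(3), the components of the space of equivalences $BG'\to BG_i$ are classifying spaces of finite groups. Since $BG''$ is simply connected, composition with $\pi$ identifies $M_J$ with the space of standard equivalences $BG'\to BG_i$. The restriction of $\pi$ to $Z_{\infty,\{i\}}$ is an equivalence. Therefore $M_J\to M_{\{i\}}$ is an equivalence for every $J$.

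The poset of the $J$ with $i\in J\subsetneq I$ has a least element. So $M_I$ maps by an equivalence to the homotopy limit of these $M_J$. The maps $u_\alpha$ define a point of that homotopy limit, which thus extends over $Z_{\infty,I}$. By the definition of the limit, for some $\alpha$ the composite $\partial Z_{\alpha,I}\to K_\nu$ extends over $Z_{\alpha,I}$ with the right effect on cohomology. The lifting property again gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Let $I$ index the factors of Lemma~\ref{split}. We first construct a cell system on $I$ of any prescribed dimension $m'$, with a map $Z_I\to Y$ that is an isomorphism in cohomology through degree $m'$.

For $J\subset I$ put $V(J)=\bigoplus_{j\notin J}V_j$. The component of $T_{V(J)}R$ at the restriction map is $R_J\otimes\F[V(J)]$, so the corresponding $\overline T$ is $R_J$. Choose a basis of $V$ adapted to the $V_j$. We run the induction of Theorem~\ref{cent} for all $J$ together, keeping compatible maps $Z_J\times BV(J)^q\to Y$. We start by restricting a single map $BV^q\to Y$.

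At stage $n$ we use the functionals dual to the monomials of degree $n$ in the generators of the $R_j$. Suppose that a monomial involves exactly the factors in $J$. We apply Lemma~\ref{step}(2) to $Z_J$ and $V(J)$, and give the new cell the support $J$. For $J'\supset J$ the map on this cell restricts to $BV(J')\subset BV(J)$, and it has the required effect on cohomology there. As in Theorem~\ref{cent}, the new spaces have cohomology $(R_J)_{\le n}$. The value of $m$ needed depends only on $d$ and $m'$.

Next fix $i\in I$, and let $\ell\ge k+2$ be even. A cell of dimension at most $\ell$ has fewer than $\ell$ elements in its support. So $Z_I^\ell$ is the union of the $Z_J^\ell$ with $i\in J$ and $|J|\le\ell$. Put $k_\ell=\ell$, and for $b=\ell,\dots,1$ let $k_{b-1}$ be the bound which Lemma~\ref{extend} provides for $d$, $b$ and $k_b$. Take $m'=k_0$.

By part (1) of that lemma there is a standard map $Z_{\{i\}}^{k_1}\to BG_i$. By part (2) and induction on $b$, we obtain compatible standard maps on all $Z_J^{k_b}$ with $i\in J$ and $|J|\le b$. The extensions for different $J$ of the same size can be chosen independently, since these spaces meet only in smaller ones. So we get a standard map $Z_I^\ell\to BG_i$ for each $i$.

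Let $G=\prod G_i$. The maps
$$Y\longleftarrow Z_I^\ell\longrightarrow BG$$
are isomorphisms in cohomology through degree $\ell$, between simply connected $p$-complete spaces. Therefore $Y$ and $BG$ have the same $k$-type.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $k\ge2d^2+3$. Let $Y=P_{N-1}X$ and $R$ be as in Lemma~\ref{proj}. Suppose first that $X$ is simply connected, so that $R^2=0$. For large $N$, Theorem~\ref{general} gives a group $G=\prod G_i$ such that $Y$ has the $k$-type of $BG$. Each simple factor has dimension at most $2d^2$. So the map from $G_i$ to the Postnikov section of $\Omega Y$ lifts to $\Omega Y$, and gives a map $G_i\to X$.

We multiply these maps in $X$, with any bracketing, to get $G\to X$. On the indecomposables of cohomology this map is the sum of the maps for the separate factors. It is therefore an isomorphism there, since all the generators have degree less than $k-1$. Both algebras are exterior on odd generators, so $H^*X\to H^*G$ is an isomorphism and $G\simeq X$.

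In general let $a=\dim R^2$. Theorem~\ref{cent} with $V=0$ gives a map $Z\to Y$ which realizes $R\to\overline R$ through as large a degree as we wish. Applying Theorem~\ref{general} to $Z$ gives maps $G_i\to\Omega Z\to X$ which account for all the generators of degree greater than $1$. We multiply these together with $a$ loops representing a basis of $H_1(X;\F)$. The result is an equivalence $(S^1)^a\times\prod G_i\to X$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AW} J. F. Adams and C. W. Wilkerson, \emph{Finite $H$-spaces and algebras over the Steenrod algebra}, Ann. of Math. 111 (1980), 95--143.
\bibitem{AH} T. Ananyan and M. Hochster, \emph{Small subalgebras of polynomial rings and Stillman's conjecture}, J. Amer. Math. Soc. 33 (2020), 291--309.
\bibitem{AGMV} K. K. S. Andersen, J. Grodal, J. M. M{\o}ller and A. Viruel, \emph{The classification of $p$-compact groups for $p$ odd}, Ann. of Math. 167 (2008), 95--210.
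\bibitem{Bou} A. K. Bousfield, \emph{Homotopy spectral sequences and obstructions}, Israel J. Math. 66 (1989), 54--104.
\bibitem{BK1} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.
\bibitem{BK2} A. K. Bousfield and D. M. Kan, \emph{The homotopy spectral sequence of a space with coefficients in a ring}, Topology 11 (1972), 79--106.
\bibitem{Bro} W. Browder, \emph{On differential Hopf algebras}, Trans. Amer. Math. Soc. 107 (1963), 153--176.
\bibitem{BM} S. R. Bullett and I. G. Macdonald, \emph{On the Adem relations}, Topology 21 (1982), 329--332.
\bibitem{CE} A. Clark and J. Ewing, \emph{The realization of polynomial algebras as cohomology rings}, Pacific J. Math. 50 (1974), 425--434.
\bibitem{DMW} W. G. Dwyer, H. R. Miller and C. W. Wilkerson, \emph{Homotopical uniqueness of classifying spaces}, Topology 31 (1992), 29--45.
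\bibitem{DW1} W. G. Dwyer and C. W. Wilkerson, \emph{Homotopy fixed-point methods for Lie groups and finite loop spaces}, Ann. of Math. 139 (1994), 395--442.
\bibitem{DW2} W. G. Dwyer and C. W. Wilkerson, \emph{The center of a $p$-compact group}, Contemp. Math. 181 (1995), 119--157.
\bibitem{DW3} W. G. Dwyer and C. W. Wilkerson, \emph{K\"ahler differentials, the $T$-functor, and a theorem of Steinberg}, Trans. Amer. Math. Soc. 350 (1998), 4919--4930.
\bibitem{ESS} D. Erman, S. V. Sam and A. Snowden, \emph{Big polynomial rings and Stillman's conjecture}, Invent. Math. 218 (2019), 413--439.
\bibitem{For} S. Forcey, \emph{Convex hull realizations of the multiplihedra}, Topology Appl. 156 (2008), 326--347.
\bibitem{HM} J. R. Harper and H. R. Miller, \emph{Looping Massey--Peterson towers}, London Math. Soc. Lecture Note Ser. 139 (1989), 69--86.
\bibitem{Hem} Y. Hemmi, \emph{On exterior $A_n$-spaces and modified projective spaces}, Hiroshima Math. J. 24 (1994), 583--605.
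\bibitem{HW} R. Huang and J. Wu, \emph{On mod $p$ $A_p$-spaces}, Algebr. Geom. Topol. 17 (2017), 2125--2144.
\bibitem{Iwa} N. Iwase, \emph{On the $K$-ring structure of $X$-projective $n$-space}, Mem. Fac. Sci. Kyushu Univ. Ser. A 38 (1984), 285--297.
\bibitem{IM} N. Iwase and M. Mimura, \emph{Higher homotopy associativity}, Lecture Notes in Math. 1370, Springer, 1989, 193--220.
\bibitem{Kum} P. G. Kumpel, \emph{On $p$-equivalences of mod $p$ $H$-spaces}, Quart. J. Math. Oxford 23 (1972), 173--178.
\bibitem{Lan} J. Lannes, \emph{Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. IH\'ES 75 (1992), 135--244.
\bibitem{Liu} A. Liulevicius, \emph{The factorization of cyclic reduced powers by secondary cohomology operations}, Mem. Amer. Math. Soc. 42 (1962).
\bibitem{Lur} J. Lurie, \emph{Derived algebraic geometry XIII: Rational and $p$-adic homotopy theory}, 2011.
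\bibitem{Mil} H. R. Miller, \emph{The Sullivan conjecture on maps from classifying spaces}, Ann. of Math. 120 (1984), 39--87; correction, 121 (1985), 605--609.
\bibitem{Not} D. Notbohm, \emph{Spaces with polynomial mod-$p$ cohomology}, Math. Proc. Cambridge Philos. Soc. 126 (1999), 277--292.
\bibitem{Ser} J.-P. Serre, \emph{Groupes finis d'automorphismes d'anneaux locaux r\'eguliers}, Colloque d'Alg\`ebre (Paris, 1967), Exp. 8.
\bibitem{Sta} J. D. Stasheff, \emph{Homotopy associativity of $H$-spaces. I, II}, Trans. Amer. Math. Soc. 108 (1963), 275--312.
\bibitem{Sul} D. Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. 100 (1974), 1--79.
\bibitem{Wil} C. W. Wilkerson, \emph{Classification of spaces of the same $n$-type for all $n$}, Proc. Amer. Math. Soc. 60 (1976), 279--285.
\bibitem{Zab} A. Zabrodsky, \emph{Homotopy associativity and finite CW complexes}, Topology 9 (1970), 121--128.
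\end{thebibliography}

\end{document}
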